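# The conformal dimension of a random group: exact asymptotics at every density

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a random group in Gromov's density model, with $m$ generators, relator length $l$ and density $0<d<1/2$. We prove that
$$\frac{\operatorname{Confdim}(\partial G)}{l\log(2m-1)}\longrightarrow \max_{0<b<d}\frac{d-b}{\log\left(1+\frac{1-2d}{b}\right)}$$
in probability as $l\to\infty$. The critical exponent of the first $\ell^p$-cohomology has the same asymptotics. As a consequence, the density can be recovered from the isomorphism class of the group, which answers a question of Ollivier.

## 1. Introduction

Fix $m\ge2$ and $0<d<1/2$. Put $q=2m-1$ and $N=\lfloor q^{dl}\rfloor$. The random group at density $d$ is
$$G=\langle s_1,\dots,s_m\mid r_1,\dots,r_N\rangle,$$
where the $r_i$ are independent uniform cyclically reduced words of length $l$. A property holds *a.a.s.* if its probability tends to $1$ as $l\to\infty$.

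A.a.s. $G$ is hyperbolic. We write $\operatorname{Confdim}(\partial G)$ for the Ahlfors regular conformal dimension of its boundary, which is a quasi-isometry invariant of $G$, and we set
$$Q(G)=\frac{\operatorname{Confdim}(\partial G)}{l\log q}.$$

### Previous results

The following bounds hold a.a.s., with a universal constant $C$.

- Mackay [M2, Theorem 1.3], improving on [M1], proved that $C^{-1}d/|\log d|\le Q(G)\le Cd/|\log d|$ for $d<1/8$. He also proved that $Q(G)\le C/(1-2d)$ for all $d<1/2$ [M1, Proposition 1.7].
- Frost [Fr] proved that $Q(G)\ge C^{-1}d(1-2d)^5/|\log(d(1/2-d))|$ for all $d<1/2$.
- Oppenheim [Op1] proved that $Q(G)\ge C^{-1}(d-1/3)$ for $d>1/3$ and $l$ divisible by $3$. His recent fixed point theorem for $d>1/4$ [Op2] gives a lower bound for the conformal dimension of the smaller order $\sqrt{l/\log l}$.

The combined state of the art, as recorded in [Fr], is
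$$\frac{d}{C|\log d|}\le Q(G)\le\frac{Cd}{(1-2d)|\log d|}.$$
These results do not show that $Q(G)$ converges at any density. They also leave open whether it stays bounded as $d\to1/2$.

Ollivier [Ol2, §IV.b] asked whether the density can be detected from the group. Mackay observed [M2, after Corollary 1.4] that asymptotically matching bounds would answer this question in his range $d<1/8$.

### New results

We determine the limit of $Q(G)$ for every $d<1/2$. Define
$$f(d)=\max_{0<b<d}\frac{d-b}{\log\left(1+\frac{1-2d}{b}\right)}.$$

For $u:G\to\mathbb R$, put $\nabla_gu(x)=u(xg)-u(x)$. Call $u$ *$p$-Dirichlet* if $\nabla_su\in\ell^p(G)$ for every generator $s$. The space $\ell^pH^1(G)$ consists of the $p$-Dirichlet functions modulo $\ell^p(G)+\mathbb R$. Let $p_c(G)=\inf\{p>1:\ell^pH^1(G)\ne0\}$.

**Theorem 1.1.** *For every $m\ge2$, $0<d<1/2$ and $\varepsilon>0$, a.a.s.*
$$(f(d)-\varepsilon)\,l\log q\ \le\ p_c(G)\ \le\ \operatorname{Confdim}(\partial G)\ \le\ (f(d)+\varepsilon)\,l\log q.$$

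The next lemma describes the limit. In particular, it blows up at density $1/2$.

**Lemma 1.2.** *The function $\Psi(d)=f(d)/d$ is an increasing homeomorphism from $(0,1/2)$ onto $(0,\infty)$. Moreover,*
$$f(d)\sim\frac d{|\log d|}\quad(d\to0),\qquad f(d)\sim\frac1{16(1-2d)}\quad(d\to\tfrac12).$$

*Proof.* Substituting $b=td$ gives
$$\Psi(d)=\max_{0\le t\le1}\frac{1-t}{\log(1+(1/d-2)/t)},$$
where the quotient is taken to be $0$ at $t=0$. The quotient is jointly continuous in $(t,d)$. For $0<t<1$ it is positive and strictly increasing in $d$. Hence $\Psi$ is continuous and strictly increasing.

The quotient is at most $1/\log(1/d-1)$. As $d\to0$, the choice $t=1/|\log d|$ gives the value $(1+o(1))/|\log d|$. Finally, the inequalities $x/(1+x)\le\log(1+x)\le x$ give $d^2\le4(1-2d)f(d)\le(1-d)^2$. ∎

The presentation is a.a.s. aspherical, so $\chi(G)=1-m+N$ and $\log\chi(G)\sim dl\log q$. Theorem 1.1 and Lemma 1.2 therefore answer Ollivier's question.

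**Corollary 1.3.** *For every $m\ge2$ and $0<d<1/2$, the isomorphism invariant*
$$\Psi^{-1}\left(\frac{\operatorname{Confdim}(\partial G)}{\log\chi(G)}\right)$$
*converges to $d$ in probability. Thus random groups at two different densities in $(0,1/2)$ are a.a.s. non-isomorphic, for any fixed numbers of generators and however the two lengths tend to infinity. If the two groups have the same $m$ and $l$, they are a.a.s. not quasi-isometric.*

### The method

View a relator as a tile with bottom of length $bl$ and two vertical sides of length $vl$. If $b+v<d$, we can prescribe the bottom and one side freely, so we can build rows of tiles. With $v$ close to $d-b$, each row multiplies horizontal length by about $1+(1-2d)/b$. It also spreads the position of a point over about $q^{(d-b)l}$ times as many group elements. This is where $f$ comes from.

The picture is that of the round trees in [G, M1, M2, Fr], but we do not embed a round tree. In Section 3 we bound collisions between finite tilings and apply this bound to harmonic functions.

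For the upper bound (Section 4), we replace the word metric by a function $D$ that discounts length by enclosed area. A calibration argument shows that no filling does better than the optimal tile. This lets us deform the Cayley graph conformally, in the manner of Floyd [Fl], at the optimal rate. Neither half of the proof uses small cancellation.

## 2. Preliminaries

Let $X$ be the Cayley complex. We write $|g|$ for word length, $|x-y|$ for word distance, and $\mathbb B(o,r)$ for the closed ball in $G$. Paths are edge paths, and $|\gamma|$ is the length of a path or word $\gamma$. Throughout, $l$ is large. Constants in $O(\cdot)$ may depend on all fixed parameters, but not on $l$.

We use three known results.

**(A)** ([G, §9.B], [Ol1], [Ol4], [DGP].) There is $C_0=C_0(d)$ such that a.a.s. $X$ is contractible, geodesic triangles in the Cayley graph are $C_0l$-slim, and $\partial G$ is a Menger curve.

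**(B)** ([Ol4]; see also [Ol2, Theorem 13].) For every $\varepsilon>0$, a.a.s. every reduced van Kampen diagram $\Delta$ with $F$ faces satisfies $|\partial\Delta|\ge(1-2d-\varepsilon)lF$.

**(C)** ([BK, Theorem 3.8(1)].) Let $G$ be a non-elementary hyperbolic group with connected boundary. Then $\operatorname{Confdim}(\partial G)$ is the infimum of those $p\ge1$ for which the $p$-Dirichlet functions that extend continuously to $G\cup\partial G$ separate the points of $\partial G$.

Functions in $\ell^p(G)+\mathbb R$ are constant at infinity, so (C) gives $p_c(G)\le\operatorname{Confdim}(\partial G)$. It remains to prove the two outer inequalities of Theorem 1.1.

### Equations between letters

Consider $k$ unknown words of length $l$. A *slot* is a pair $(i,j)$, standing for the $j$th letter of the $i$th word. An *equation* requires the letters in two given slots to be equal, or requires them to be mutually inverse. A system of equations generates an equivalence relation on slots. Its *rank* is the number of slots minus the number of classes.

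**Lemma 2.1.** *Given a system of rank $\rho$ on $k$ words, the expected number of $k$-tuples of distinct indices in $\{1,\dots,N\}$ whose relators solve it is at most $2^kq^{dlk-\rho}$.*

*Proof.* Reveal $k$ independent uniform reduced words letter by letter. Given the past, each letter takes any specified value with probability at most $1/q$. In a solution, every slot that is not the first in its class is determined by the past. So the system holds with probability at most $q^{-\rho}$. A uniform reduced word is cyclically reduced with probability at least $1/2$, and there are at most $q^{dlk}$ tuples. ∎

### Diagrams

Van Kampen diagrams are finite, planar and contractible, and have a base point on the boundary. Each face carries a relator index, a starting point and an orientation. The *shape* of a diagram is obtained by forgetting the indices and the edge labels. We write $\operatorname{Area}$ for the least number of faces in a diagram for a given word or closed path. A diagram of least area is reduced.

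Every edge has two *sides*. Each side belongs either to a face or to the boundary path, and a side belonging to a face carries a slot of that face's relator. In a reduced diagram, two face-sides of the same edge never carry the same slot.

**Lemma 2.2.** *Fix $K$. There is a deterministic list of $l^{O(1)}$ shapes, each with $O(1)$ faces, for which the following holds a.a.s. If the boundary word of a reduced diagram is a concatenation of two reduced words of total length at most $Kl$, then its shape is in the list.*

*Proof.* By (B), such a diagram has $O(1)$ faces, and hence $O(l)$ edges. Since relators are cyclically reduced, a vertex of degree one gives a cancellation in the cyclic boundary word. So there are at most two such vertices. The $1$-skeleton is therefore a subdivision of one of $O(1)$ plane graphs. There are $l^{O(1)}$ choices for the subdivision, base point, starting points and orientations. ∎

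## 3. The lower bound

**Proposition 3.1.** *Let $0<c<f(d)$. A.a.s. $\ell^pH^1(G)=0$ for all $1<p\le cl\log q$.*

By the definition of $f$, we can choose $b,v>0$ with
$$b+v<d,\qquad c\log H<v,\qquad\text{where } H=\frac{1-b-2v}{b}>1.$$
Put $C_1=3C_0+5$ and $C_2=1+H/(b(H-1))$. Fix an integer $n$, independent of $l$, such that $nv>C_1$ and
$$C_2H^ne^{-(nv-C_1)/c}\le\tfrac14.\tag{1}$$
Let $B=\lceil bl\rceil$ and $V=\lceil vl\rceil$. Then $dl-B-V$ is positive and grows linearly in $l$.

### 3.1. Sectors

For each integer $1\le L_0\le B$ we build a planar disc $Y=Y_{L_0}$, called a *sector*. Start with a horizontal path $P_0$ of length $L_0$.

Given a horizontal path $P_i$ of length $L_i$, cut it in some fixed way into $k_i=\lceil L_i/B\rceil$ *segments* with lengths in $[1,B]$. If $i=n$, stop. Otherwise, attach a vertical path of length $V$, called a *post*, at each of the $k_i+1$ endpoints of segments. Over a segment of length $j$, join the tips of the two posts by a horizontal path of length $l-2V-j$, and fill the resulting cycle with a $2$-cell, called a *tile*. These $k_i$ tiles form a *row*, and their tops form $P_{i+1}$.

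We have $L_{i+1}=k_i(l-2V)-L_i\le HL_i+l$. Thus $L_i\le lH^{i+1}/(H-1)$, and
$$k_i\le C_2H^i.\tag{2}$$
Let $F$ be the number of tiles, and let $I$ be the number of edges lying on two tiles. Then $F\le F_0:=\lceil nC_2H^n\rceil$.

Call an edge *pinned* if it contains an endpoint of a post or of a segment. Label vertical pinned edges by $s_1$, read upwards, and horizontal pinned edges by $s_2$, read rightwards. There are $O(1)$ pinned edges. Two consecutive pinned edges on the boundary of a tile never cancel.

Fix $F_0$ disjoint subsets of $\{1,\dots,N\}$, each of size $N'=\lfloor N/F_0\rfloor$, and give each tile its own subset, called its *pool*. A *realization* of $Y$ is a choice of one index from the pool of each tile, subject to the following condition. When the chosen relators are written counterclockwise around their tiles, starting at the lower left corners, the labels agree on shared edges and agree with the pinned labels.

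A realization defines a map $\phi:Y\to X$ sending the left end of $P_0$ to $1$. We denote the realization by $\phi$ too. The map need not be injective.

Let $\mathcal V$ be the set of reduced words of length $V$ that begin and end with $s_1$. Let $\mathcal W$ be the set of reduced words with length in $[1,B]$ that begin and end with $s_2$. In any realization, posts read words of $\mathcal V$, segments read words of $\mathcal W$, and each $P_i$ reads a reduced word. For $w\in\mathcal W$, let $\Omega_w$ be the set of realizations of $Y_{|w|}$ in which $P_0$ reads $w$.

**Lemma 3.2.** *A.a.s. the following hold for all $w\in\mathcal W$.*

1. $|\Omega_w|\ge q^{dlF-I-l}$.
2. *For a uniform element of $\Omega_w$, the $n$-tuple of words on the leftmost posts takes each value in $\mathcal V^n$ with probability $(1+O(l^{-2}))|\mathcal V|^{-n}$. The same holds for the rightmost posts.*

*Proof.* Let $t$ be a tile whose bottom has length $b_t$. Prescribe reduced labels on its left post and its bottom that agree with the pinned labels. Let $\pi_t$ be the probability that a random relator matches these labels and all other pinned labels of $t$.

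The left post and the bottom form an arc whose end edges are pinned. So the number of cyclically reduced completions, and hence $\pi_t$, does not depend on the prescribed labels. The edges still to be labelled form $O(1)$ arcs. An arc of length $j\ge1$ between two labelled edges has at least $q^{j-1}$ reduced fillings. Therefore
$$N'\pi_t\ge q^{dl-V-b_t-O(1)},$$
which is exponentially large in $l$.

The number of matching indices in the pool of $t$ is binomial with mean $N'\pi_t$. By Chernoff's bound, it lies in $(1\pm l^{-2})N'\pi_t$ except with probability at most $2\exp(-N'\pi_t/(3l^4))$. There are only exponentially many choices of sector, tile and prescribed labels. So a.a.s. all these estimates hold simultaneously.

Now fix $w$ and the words on the leftmost posts. Fill the tiles row by row, from left to right. When we reach a tile, the labels already imposed on it are exactly those on its left post, its bottom and its pinned edges. The number of realizations obtained is thus $(1+O(l^{-2}))\prod_tN'\pi_t$. This proves part 2 for the leftmost posts. The mirror argument proves it for the rightmost posts.

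Finally, $|\mathcal V|\ge q^{V-3}$ and $\sum_t(V+b_t)=I+nV+|w|$. Hence $|\Omega_w|\ge q^{dlF-I-|w|-O(1)}$, which gives part 1. ∎

### 3.2. Collisions

For $w\in\mathcal W$ and a vertex $y$ of $P_n\subset Y_{|w|}$, let $\nu_{w,y}$ be the law of $\phi(y)\in G$ for uniform $\phi\in\Omega_w$.

**Lemma 3.3.** *A.a.s. $\|\nu_{w,y}\|_2^2\le q^{-nV+3l}$ for all $w$ and $y$.*

*Proof.* By Lemma 3.2, it suffices to show that a.a.s., for every sector $Y$ and every vertex $y\in P_n$,
$$\#\{(\phi,\phi'):\phi(y)=\phi'(y)\}\le q^{2(dlF-I)-nV+l},\tag{3}$$
where $\phi$ and $\phi'$ range over all realizations of $Y$.

Let $\tau$ be the path that goes up the left side of $Y$ and then along $P_n$ to $y$. It has length $O(l)$ and reads a reduced word in every realization. If $\phi(y)=\phi'(y)$, choose a reduced diagram $\Delta$ for the loop $\phi(\tau)\phi'(\tau)^{-1}$.

Regard $\phi$ and $\phi'$ as defined on two copies of $Y$. The *type* of $(\phi,\phi',\Delta)$ records the shape of $\Delta$, together with the pattern of equalities among the indices on the faces of $\Delta$ and on the tiles of the two copies. By Lemma 2.2, we need only consider a deterministic list of $l^{O(1)}$ types. Fix one of them.

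Since the pools are disjoint, two of the $2F$ tiles can have the same index only if they are copies of the same tile. Let $Z$ be the set of tiles of $Y$ whose two copies have the same index. There are $2F-|Z|$ *old* indices, namely those used by tiles. Let $k$ be the number of *new* indices, which occur only in $\Delta$. Let $I_Z$ be the number of edges lying on two tiles of $Z$, and let $n_0$ be the number of rows containing no tile of $Z$.

The type imposes two kinds of equations on the slots of these $2F-|Z|+k$ relators.

*Equations from the sectors.* Each interior edge of each copy of $Y$ gives an equation. The two equations over an edge of $Y$ coincide if both adjacent tiles are in $Z$, and otherwise have rank two. Different edges of $Y$ involve different slots. So these equations have rank $2I-I_Z$. Call their equivalence classes *variables*. Each slot of a new relator is a variable by itself.

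*Equations from $\Delta$.* A boundary side of an edge of $\Delta$ corresponds to an edge of $\tau$ in one copy of $Y$. That edge lies on exactly one tile, and so specifies a slot. Thus both sides of every edge of $\Delta$ carry slots, and the edge gives an equation between them. Call a variable *tied* if one of these equations relates it to a different variable. These equations increase the rank by at least half the number of tied variables.

All $kl$ new slots are tied, because $\Delta$ is reduced and its boundary sides carry old slots.

Next, choose a row containing no tile of $Z$, one of the two copies of $Y$, and a height $j\in\{1,\dots,V\}$. Let $\mathcal E$ be the set of variables given by the $j$th edges of the posts of that row in that copy. We claim that some variable in $\mathcal E$ is tied.

Count the sides in $\Delta$ that carry a variable of $\mathcal E$. A face contributes two if its index is that of a tile in the chosen row and copy, and contributes none otherwise. The boundary contributes exactly one, since $\tau$ crosses the row once and the two copies of this row share no index. The total is odd. So some edge has exactly one side carrying a variable of $\mathcal E$, and that variable is tied. This proves the claim.

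The $2n_0V$ sets $\mathcal E$ are disjoint. The whole system therefore has rank
$$\rho\ge2I-I_Z+\tfrac12kl+n_0V.$$

To bound $I_Z$, assign each edge lying on two tiles of $Z$ to the tile whose bottom or left post contains it. Each tile receives at most $B+V\le dl$ edges. In each of the $n-n_0$ rows that contain a tile of $Z$, the leftmost such tile receives no edge of its left post. Hence
$$I_Z\le dl|Z|-(n-n_0)V.$$
Since $d<1/2$, we obtain
$$dl(2F-|Z|+k)-\rho\le2(dlF-I)-nV.$$

By Lemma 2.1, the expected number of solutions of this type is $O(q^{2(dlF-I)-nV})$. The pair $(\phi,\phi')$ is determined by the type and the solution. There are $l^{O(1)}$ choices of $Y$, $y$ and type, so Markov's inequality gives (3). ∎

### 3.3. Operator norms

For a probability measure $\nu$ on $G$, let $A_\nu u(x)=\sum_g\nu(g)u(xg)$. We need the rapid decay inequality of Jolissaint and de la Harpe [J, H], with its dependence on the hyperbolicity constant. We include a proof by centroids; compare [S].

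**Lemma 3.4.** *Suppose that geodesic triangles in the Cayley graph are $\delta$-slim and that $\nu$ is supported in $\mathbb B(1,R)$. Put $\delta'=\delta+1$ and $\Lambda=(R+2\delta'+1)|\mathbb B(1,\delta')|$. Then for all $p\ge2$,*
$$\|A_\nu\|_{p\to p}\le(\Lambda^3\|\nu\|_2^2)^{1/p}.$$

*Proof.* Fix a geodesic $[1,g]$ for each $g\in G$. Let $S(g)$ be the set of vertices within $\delta'$ of $[1,g]$ and within $R+\delta'$ of $g$. Then $|S(g)|\le\Lambda$.

Suppose that $|x-y|\le R$. Some vertex $z$ lies within $\delta'$ of each of $[1,x]$, $[1,y]$ and $x[1,x^{-1}y]$. It satisfies $z\in S(x)\cap S(y)$ and $x^{-1}z\in S(x^{-1}y)$. Write $x=za$ and $y=za'$. For nonnegative $\xi,\zeta\in\ell^2(G)$, we get
$$\sum_{x,y}\xi(x)\nu(x^{-1}y)\zeta(y)\le\sum_{z,a,a'}M_1(z,a)M_2(a,a')M_3(a',z),$$
where
$$\begin{aligned}
M_1(z,a)&=\xi(za)\,\mathbf 1[z\in S(za)],\\
M_2(a,a')&=\nu(a^{-1}a')\,\mathbf 1[a^{-1}\in S(a^{-1}a')],\\
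M_3(a',z)&=\zeta(za')\,\mathbf 1[z\in S(za')].
\end{aligned}$$
The right-hand sum is at most the product of the three Hilbert–Schmidt norms, which is at most $\Lambda^{3/2}\|\xi\|_2\|\nu\|_2\|\zeta\|_2$. This proves the case $p=2$. Interpolating with $\|A_\nu\|_{\infty\to\infty}\le1$ gives the rest. ∎

For $\nu=\nu_{w,y}$ we can take $R=O(l)$ and $\delta=C_0l$, so $\Lambda^3\le q^{(3C_0+1)l}$ for large $l$. By Lemmas 3.3 and 3.4, together with (1) and (2), a.a.s.
$$k_n\,q^{l/p}\,\|A_{\nu_{w,y}}\|_{p\to p}\le C_2H^nq^{-(nv-C_1)l/p}\le\tfrac14\tag{4}$$
for all $w$, all $y$ and all $2\le p\le cl\log q$.

### 3.4. Proof of Proposition 3.1

Fix a presentation satisfying Lemma 3.2 and (4). First let $2\le p\le cl\log q$, and let $u$ be $p$-Dirichlet.

Let $\mu$ be the law in $G$ of a product of $n$ independent uniform words of $\mathcal V$. If $y_0$ is the left end of $P_n$, then $\mu\le2\nu_{w,y_0}$ by Lemma 3.2. Hence $\|A_\mu\|_{p\to p}\le1/2$. After adding to $u$ the $\ell^p$ function $(1-A_\mu)^{-1}(A_\mu u-u)$, we may assume that $A_\mu u=u$. We show that $u$ is now constant.

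Put
$$M=\max_{w\in\mathcal W}\|\nabla_wu\|_p,\qquad\Phi(x)=\max_{w\in\mathcal W}|\nabla_wu(x)|.$$
Since $|\mathcal W|\le q^l$, we have $\|\Phi\|_p\le q^{l/p}M$. The words $s_2$ and $s_2s_is_2$ belong to $\mathcal W$. So $\|\nabla_{s_i}u\|_p\le3M$ for every $i$, and $\|\nabla_gu\|_p\le3|g|M$ for every $g$.

Fix $w\in\mathcal W$. Let $y_0,\dots,y_{k_n}$ be the endpoints of the segments of $P_n$, from left to right, and let $\mathbb E$ denote the average over $\phi\in\Omega_w$. Define
$$U_-(x)=\mathbb E\,u(x\phi(y_0)),\qquad U_+(x)=\mathbb E\,u(x\phi(y_{k_n})).$$
Each segment reads a word of $\mathcal W$, so pointwise
$$|U_+-U_-|\le\sum_{j=0}^{k_n-1}A_{\nu_{w,y_j}}\Phi.$$
By (4), $\|U_+-U_-\|_p\le M/4$.

Since $\sum_g\mu(g)\nabla_gu=0$, we have
$$U_--u=\sum_g\big(\nu_{w,y_0}(g)-\mu(g)\big)\nabla_gu.$$
Both measures are supported in $\mathbb B(1,nV)$, and their $\ell^1$ distance is $O(l^{-2})$ by Lemma 3.2. So $\|U_--u\|_p=O(M/l)$. The law of $w^{-1}\phi(y_{k_n})$ has the same two properties, so $\|U_+-u(\,\cdot\,w)\|_p=O(M/l)$. The implied constants do not depend on $w$, $p$ or $u$.

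Combining the three estimates and maximizing over $w$ gives
$$M\le M/4+O(M/l).$$
For large $l$ this forces $M=0$, so $u$ is constant.

Now let $1<p<2$. Interpolating between $\ell^1$ and $\ell^2$ gives $\|A_\mu\|_{p\to p}<1$. So we can again arrange that $A_\mu u=u$ by adding an $\ell^p$ function. A $p$-Dirichlet function is $2$-Dirichlet, so $u$ is constant by the argument above. ∎

## 4. The upper bound

**Proposition 4.1.** *Let $c>f(d)$. A.a.s. $\operatorname{Confdim}(\partial G)\le cl\log q$.*

By continuity of $f$, we can choose $d'\in(d,1/2)$ and $\kappa$ with
$$1/c<\kappa<1/f(d').$$
Put $s=c\kappa>1$ and $\alpha=1-2d'$. Choose $\theta\in(0,1)$ with $\alpha/(1-\theta)<1-2d$.

### 4.1. Length discounted by area

The complex $X$ is contractible and $2$-dimensional. So every $1$-cycle $z$ bounds a unique finite $2$-chain $\sigma(z)$, which depends linearly on $z$. Write $\|\cdot\|$ for the $\ell^1$ norm of a chain. By (B), a.a.s. every closed path $\gamma$ satisfies
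$$\alpha l\|\sigma(\gamma)\|\le\alpha l\operatorname{Area}(\gamma)\le(1-\theta)|\gamma|.\tag{5}$$

For $x,y\in G$, define
$$D(x,y)=\tfrac12\min_{\gamma,\gamma'}\Big(|\gamma|+|\gamma'|-\alpha l\,\|\sigma(\gamma-\gamma')\|\Big),$$
where $\gamma$ and $\gamma'$ range over paths from $x$ to $y$. By (5), the expression in parentheses is at least $\theta(|\gamma|+|\gamma'|)$, so the minimum exists. The function $D$ is left-invariant, and
$$\theta|x-y|\le D(x,y)\le|x-y|,\qquad D(x',y)\le D(x,y)+|x-x'|.\tag{6}$$
For the last inequality, prefix the same geodesic to both paths.

**Lemma 4.2.** *There is $C_3$, independent of $l$, with the following property. Each path of a minimizing pair for $D(x,y)$ reads a reduced word and lies within $C_3l$ of any geodesic from $x$ to $y$.*

*Proof.* Replace a subpath $\gamma_1$ of one of the two paths by a geodesic $\lambda$ with the same endpoints. By minimality and (5),
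$$0\le|\lambda|-|\gamma_1|+(1-\theta)(|\lambda|+|\gamma_1|).$$
Thus $|\gamma_1|\le(2/\theta)|\lambda|$. So both paths are $(2/\theta,0)$-quasigeodesics, and in particular they do not backtrack. Divide the metric by $l$ and apply the Morse lemma in the resulting $C_0$-hyperbolic space. ∎

### 4.2. The growth of $D$

The next lemma uses Ollivier's method for handling repeated relators [Ol1]. Counts of this kind appear in his work on cogrowth [Ol3].

**Lemma 4.3.** *Fix $K$. A.a.s.*
$$\sum_{(w,w')}q^{-\frac12\left(|w|+|w'|-(1-2d)l\operatorname{Area}(w{w'}^{-1})\right)}\le q^l,$$
*where the sum is over pairs of reduced words with $w=_Gw'$ and $|w|+|w'|\le Kl$.*

*Proof.* Choose a diagram of least area for each pair. Group the pairs according to $|w|$, the shape of the diagram, and the partition of its faces by relator index. By Lemma 2.2, there are $l^{O(1)}$ groups, and the number of faces is bounded by a constant $F_1\ge1$. It suffices to show that a.a.s. every group contributes at most $4q^{l/2}$.

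Fix a group. Suppose its shape has $F$ faces, $I$ edges with two face-sides, and $J$ edges with no face-side. Counting sides gives $|w|+|w'|=lF-2I+2J$. So each pair in the group has weight
$$q^{-(dlF-I+J)}.$$
Once the indices on the faces are known, there are at most $4q^J$ ways to label the remaining $J$ edges so that $w$ and $w'$ are reduced. It remains to bound the number of choices of indices by $q^{dlF-I+l/2}$. We may assume that $F\ge1$.

Let the classes of the partition have sizes $m_1\ge\dots\ge m_k$, and put $m_{k+1}=0$. Order the slots lexicographically. Each of the $I$ edges gives an equation between two distinct slots; assign the edge to the later one. Let $\rho_i$ be the number of slots of the $i$th relator that receive an edge. Each slot of that relator occurs on $m_i$ sides, so
$$I\le\sum_im_i\rho_i.$$

The equations involving only the first $j$ relators have rank at least $\rho_1+\dots+\rho_j$. Put
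$$e_j=\frac l{2F_1}+\sum_{i\le j}(dl-\rho_i).$$
By Lemma 2.1 and Markov's inequality, a.a.s. these equations have at most $q^{e_j}$ solutions in distinct indices, simultaneously for all groups and all $j$.

If the group is nonempty, it follows that $e_j\ge0$ for every $j$. Hence
$$e_k\le\sum_j(m_j-m_{j+1})e_j=\frac{m_1l}{2F_1}+\sum_im_i(dl-\rho_i)\le\frac l2+dlF-I.$$
This is the required bound. ∎

**Lemma 4.4.** *A.a.s. $\sum_{g\in G}q^{-sD(1,g)}<\infty$.*

*Proof.* Fix an integer $K$ with $(s-1)\theta K>4sC_3+1$, and put $L=Kl$.

If $|g|=L$, a minimizing pair for $D(1,g)$ reads two reduced words of total length at most $2L/\theta$. Since $\alpha\|\sigma\|\le(1-2d)\operatorname{Area}$, Lemma 4.3 shows that a.a.s. $\sum_{|g|=L}q^{-D(1,g)}\le q^l$. By (6),
$$\Sigma:=\sum_{|g|=L}q^{-sD(1,g)}\le q^{l-(s-1)\theta L}<q^{-4sC_3l}.\tag{7}$$

Now let $kL\le|g|<(k+1)L$. On a geodesic from $1$ to $g$, let $x_i$ be the vertex with $|x_i|=iL$, for $0\le i\le k$. Put $x_{k+1}=g$. Let $(\gamma,\gamma')$ be a minimizing pair for $D(1,g)$.

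For $1\le i\le k$, let $y_i$ be the first vertex of $\gamma$ with $|y_i|=iL$. These vertices occur in order, and $|y_i-x_i|\le2C_3l$ by Lemma 4.2. At each $y_i$, insert into $\gamma$ a geodesic to $x_i$ followed by its reverse. Modify $\gamma'$ in the same way. This adds at most $8C_3lk$ to the total length and does not change the chain $\gamma-\gamma'$.

The new pair is a concatenation of pairs of paths from $x_i$ to $x_{i+1}$, for $0\le i\le k$. By linearity of $\sigma$ and the triangle inequality,
$$\sum_{i=0}^kD(x_i,x_{i+1})\le D(1,g)+4C_3lk.$$
The element $g$ is determined by the increments $x_i^{-1}x_{i+1}$. So
$$\sum_gq^{-sD(1,g)}\le|\mathbb B(1,L)|\sum_{k\ge0}\big(q^{4sC_3l}\,\Sigma\big)^k,$$
which is finite by (7). ∎

### 4.3. Calibration

From now on, fix a presentation satisfying (A), (5) and Lemma 4.4. For $h:G\to\mathbb R$ and an oriented edge $e$ from $x$ to $y$, write $\nabla h(e)=h(y)-h(x)$. The boundary of a $2$-cell is treated as a closed path of length $l$, with edges counted with multiplicity.

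**Lemma 4.5.** *Choose any vertex $o$ and any orientations of the $2$-cells of $X$. There are a function $h:G\to\mathbb R$ and a real $1$-cochain $\beta$ such that:*

1. $D(o,y)\le h(y)\le|o-y|$ *for every vertex $y$;*
2. $|\nabla h(e)|+|\beta(e)|\le1$ *for every edge $e$;*
3. $\beta(\partial C)=\alpha l$ *for every $2$-cell $C$ with its chosen orientation.*

*Proof.* Since $X$ is contractible and $2$-dimensional, some $1$-cochain $\beta_0$ satisfies part 3. If $\gamma$ and $\gamma'$ have the same endpoints, then by (5),
$$|\beta_0(\gamma)-\beta_0(\gamma')|\le\alpha l\|\sigma(\gamma-\gamma')\|\le|\gamma|+|\gamma'|.\tag{8}$$

Define
$$h_\pm(y)=\inf_{\gamma:\,o\to y}\big(|\gamma|\mp\beta_0(\gamma)\big).$$
These infima are finite, by (8) with $\gamma'$ fixed. Appending an edge to a path shows that $\nabla h_\pm(e)\pm\beta_0(e)\le1$. Applying this to both orientations of $e$ gives $|\nabla h_\pm\pm\beta_0|\le1$.

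Put
$$h=\tfrac12(h_++h_-),\qquad\beta=\beta_0+\tfrac12\nabla(h_+-h_-).$$
Then $\beta$ satisfies part 3. Also $\nabla h\pm\beta=\nabla h_\pm\pm\beta_0$, which gives part 2. Finally,
$$2h(y)=\inf_{\gamma,\gamma':\,o\to y}\big(|\gamma|+|\gamma'|-\beta_0(\gamma-\gamma')\big).$$
This is at least $2D(o,y)$ by (8). Taking $\gamma=\gamma'$ geodesic shows that it is at most $2|o-y|$. ∎

The next lemma is where $f$ enters the upper bound. A real function on vertices is extended to unoriented edges by taking the smaller of its values at the two endpoints.

**Lemma 4.6.** *There is $c_0>0$, depending only on $d'$ and $\kappa$, with the following property. Let $h,\beta$ be as in Lemma 4.5, let $R>0$, and put*
$$\varphi(e)=\min\{1,\exp(-\kappa(h(e)-R)/l)\}.$$
*Then every $2$-cell $C$, with its chosen orientation, satisfies*
$$\sum_{e\in\partial C}\varphi(e)\beta(e)\ge c_0\,l\,\max_{e\in\partial C}\varphi(e).$$

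*Proof.* Suppose that the negative values of $\beta$ along $\partial C$ sum to $-bl$, where $b\ge0$. The positive values then sum to $(b+\alpha)l$. By part 2 of Lemma 4.5,
$$\sum_{e\in\partial C}|\nabla h(e)|\le l-(2b+\alpha)l=2(d'-b)l.$$
So $b\le d'$, and the oscillation of $h$ on the closed path $\partial C$ is at most $(d'-b)l$. Consequently $\min_{\partial C}\varphi\ge e^{-\kappa(d'-b)}\max_{\partial C}\varphi$, and
$$\sum_{e\in\partial C}\varphi(e)\beta(e)\ge\Big[(b+\alpha)e^{-\kappa(d'-b)}-b\Big]\,l\max_{\partial C}\varphi.$$

The bracket is positive at $b=0$. For $0<b\le d'$, it is positive exactly when
$$\kappa(d'-b)<\log\left(1+\frac{1-2d'}b\right),$$
and this holds because $\kappa f(d')<1$. Let $c_0$ be the minimum of the bracket on $[0,d']$. ∎

### 4.4. The conformal deformation does not collapse

For a vertex $o$, give each edge $e$ the weight $\omega_o(e)=\exp(-\kappa D(o,e)/l)$. Let $\omega_o(\gamma)$ be the sum of the weights along a path $\gamma$. From here on, constants may depend on the presentation.

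**Lemma 4.7.** *There is $c_1>0$ with the following property. If $x\ne y$, if $o$ is a vertex of a geodesic $\lambda$ from $x$ to $y$, and if $\gamma$ is any path from $x$ to $y$, then $\omega_o(\gamma)\ge c_1$.*

*Proof.* Let $R$ be a large integer, to be chosen independently of $x,y,o,\lambda,\gamma$. If $\gamma$ meets $\mathbb B(o,R-1)$, then $\omega_o(\gamma)\ge e^{-\kappa R/l}$ by (6). So assume that it does not. Then $\lambda$ extends for distance at least $R$ on both sides of $o$.

Write $\sigma=\sigma(\lambda-\gamma)=\sum_C\sigma_CC$, and orient the cells so that all $\sigma_C\ge0$. Let $\mathcal C_k$ be the set of cells with a vertex in $\mathbb B(o,k-1)$. We first show that
$$\sum_{C\in\mathcal C_R}\sigma_C\ge R^2/l^2.\tag{9}$$

For $1\le k\le R$, let $\sigma_k$ be the restriction of $\sigma$ to $\mathcal C_k$. Let $\lambda_k$ be the subpath of $\lambda$ of length $2k$ centred at $o$. On edges with an endpoint in $\mathbb B(o,k-1)$, the chains $\partial\sigma_k$, $\partial\sigma$ and $\lambda_k$ agree. Thus $z_k=\lambda_k-\partial\sigma_k$ vanishes on these edges, and it equals $-\partial\sigma_k$ on all other edges.

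The boundary of $z_k$ is the difference of two vertices at distance $2k$. Pairing $z_k$ with the gradient of the distance from one of them gives $\|z_k\|\ge2k$. Hence
$$2k\le l\sum_C\sigma_C,$$
where this sum is over the cells with vertices both inside and outside $\mathbb B(o,k-1)$. Each cell occurs for at most $l$ values of $k$. Summing over $k$ proves (9).

Apply Lemmas 4.5 and 4.6 with this vertex $o$, these orientations and this $R$. Since $h\le|o-\cdot\,|$, every $C\in\mathcal C_R$ has $\max_{\partial C}\varphi=1$. Evaluate the cochain $\varphi\beta$ on $\partial\sigma=\lambda-\gamma$. Every cell contributes a nonnegative amount, and $|\beta|\le1$. So (9) gives
$$c_0R^2/l\le\sum_{e\in\lambda}\varphi(e)+\sum_{e\in\gamma}\varphi(e).$$

We have $h\ge D(o,\cdot)\ge\theta|o-\cdot\,|$. The first sum is therefore at most
$$2\sum_{j\ge0}\min\{1,e^{-\kappa(\theta j-R)/l}\}\le2R/\theta+C_4,$$
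where $C_4$ depends only on $\kappa$, $\theta$ and $l$. The second sum is at most $e^{\kappa R/l}\omega_o(\gamma)$.

Choose $R$ so that $c_0R^2/l\ge2R/\theta+C_4+1$. Then $\omega_o(\gamma)\ge e^{-\kappa R/l}$ in this case too, and we can take $c_1=e^{-\kappa R/l}$. ∎

### 4.5. Proof of Proposition 4.1

Let $\varrho(x,y)$ be the infimum of $\omega_1(\gamma)$ over paths $\gamma$ from $x$ to $y$. For $x\ne y$, choose a geodesic $\lambda$ from $x$ to $y$. Let $o$ be a vertex of $\lambda$ nearest to $1$, and put $r=|o|$. We claim that
$$c_1e^{-\kappa r/l}\le\varrho(x,y)\le C_5e^{-\kappa\theta r/(3l)}\tag{10}$$
for a constant $C_5$.

By (6), $\omega_1\ge e^{-\kappa r/l}\omega_o$, so the lower bound follows from Lemma 4.7. A vertex of $\lambda$ at distance $j$ from $o$ has word length at least $\max(r,j-r)\ge(r+j)/3$. Using (6) and summing the weights along $\lambda$ gives the upper bound.

The number $r$ differs by a bounded amount from the Gromov product of $x$ and $y$ at $1$. The upper bound in (10) therefore shows that $\varrho$ extends continuously to $(G\cup\partial G)^2$. The lower bound shows that $\varrho(\xi,\xi')>0$ for distinct $\xi,\xi'\in\partial G$. Thus the continuous functions $u_\xi=\varrho(\cdot,\xi)$, for $\xi\in\partial G$, separate the points of $\partial G$.

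Finally, $|\nabla u_\xi(e)|\le\omega_1(e)$ for every edge $e$. For $p=cl\log q$, Lemma 4.4 gives
$$\sum_e\omega_1(e)^p\le2m\sum_{g\in G}e^{-p\kappa D(1,g)/l}=2m\sum_{g\in G}q^{-sD(1,g)}<\infty.$$
So every $u_\xi$ is $p$-Dirichlet, and (C) gives $\operatorname{Confdim}(\partial G)\le p$. ∎

Propositions 3.1 and 4.1 complete the proof of Theorem 1.1.

## References

[BK] M. Bourdon and B. Kleiner, *Some applications of $\ell_p$-cohomology to boundaries of Gromov hyperbolic spaces*, Groups Geom. Dyn. 9 (2015), 435–478.

[DGP] F. Dahmani, V. Guirardel and P. Przytycki, *Random groups do not split*, Math. Ann. 349 (2011), 657–673.

[Fl] W. Floyd, *Group completions and limit sets of Kleinian groups*, Invent. Math. 57 (1980), 205–218.

[Fr] J. Frost, *Round trees and conformal dimension in random groups: low density to high density*, arXiv:2204.05165.

[G] M. Gromov, *Asymptotic invariants of infinite groups*, London Math. Soc. Lecture Note Ser. 182, 1993.

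[H] P. de la Harpe, *Groupes hyperboliques, algèbres d'opérateurs et un théorème de Jolissaint*, C. R. Acad. Sci. Paris Sér. I 307 (1988), 771–774.

[J] P. Jolissaint, *Rapidly decreasing functions in reduced $C^*$-algebras of groups*, Trans. Amer. Math. Soc. 317 (1990), 167–196.

[M1] J. M. Mackay, *Conformal dimension and random groups*, Geom. Funct. Anal. 22 (2012), 213–239.

[M2] J. M. Mackay, *Conformal dimension via subcomplexes for small cancellation and random groups*, Math. Ann. 364 (2016), 937–982; arXiv:1409.0802.

[Ol1] Y. Ollivier, *Sharp phase transition theorems for hyperbolicity of random groups*, Geom. Funct. Anal. 14 (2004), 595–679.

[Ol2] Y. Ollivier, *A January 2005 invitation to random groups*, Ensaios Matemáticos 10, 2005.

[Ol3] Y. Ollivier, *Cogrowth and spectral gap of generic groups*, Ann. Inst. Fourier 55 (2005), 289–317.

[Ol4] Y. Ollivier, *Some small cancellation properties of random groups*, Internat. J. Algebra Comput. 17 (2007), 37–51.

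[Op1] I. Oppenheim, *Banach Zuk's criterion for partite complexes with application to random groups*, arXiv:2112.02929.

[Op2] I. Oppenheim, *The property (T) threshold for random groups and Banach fixed point properties*, arXiv:2609.21255.

[S] M. Sapir, *The rapid decay property and centroids in groups*, J. Topol. Anal. 7 (2015), 513–541.
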